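\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\Mbar}{\overline{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\NE}{\mathrm{NE}}
\newcommand{\NEbar}{\overline{\mathrm{NE}}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\dirr}{\delta_{\mathrm{irr}}}
\newcommand{\defn}{\textbf}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{MainThm}{Theorem \ref{thm:main}}
\newtheorem*{UndThm}{Theorem \ref{thm:undecidable}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{strategy}[thm]{Strategy}
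\numberwithin{equation}{section}

\title[The cone of curves of $\Mbar_{0,n}$]{Universality and undecidability for the\\ cone of curves of $\Mbar_{0,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cone of curves of every smooth projective variety defined over $\Qbar$ is a linear section of the cone of curves of $\Mbar_{0,n}$ for large $n$, and likewise for the closed cones. We deduce that, for each large $n$, no algorithm decides whether a curve class on $\Mbar_{0,n}$ has an effective multiple. Both results extend to $\Mbar_g$ for infinitely many $g$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Mbar_{0,n}$ be the moduli space of stable rational curves with $n$ marked points, over $\CC$. Its log canonical embedding is well understood. Keel and Tevelev \cite{KT} factored this embedding through $\PP^1\times\cdots\times\PP^{n-3}$, Monin and Rana \cite{MR} proposed cubic equations for the image, and Gillespie, Griffin and Levinson \cite{GGL} proved that these equations define it. To study the other embeddings, one must first know which line bundles are ample. By Kleiman's criterion, this is a question about the cone $\NE(\Mbar_{0,n})$ spanned by the classes of curves, and its closure $\NEbar(\Mbar_{0,n})$.

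The F-conjecture predicted that both cones are spanned by the finitely many one-dimensional boundary strata, called \defn{F-curves}. Gibney, Keel and Morrison \cite{GKM} showed that this would also determine the ample cone of $\Mbar_g$. The conjecture holds for $n\le 8$ \cite{KM,FM}, but Alexeev has recently disproved it, both in positive characteristic \cite{Ap} and in characteristic zero \cite{A}. This raises the question of what description should replace it.

In this paper, we show that $\NE(\Mbar_{0,n})$ has no computable description, and that as $n$ grows it exhibits the cone of curves of every smooth projective variety over $\Qbar$.

\begin{definition}\label{def:slice}
A complex projective variety $X$ is a \defn{numerical slice} of another one $M$ if there is an injective linear map $\iota:N_1(X)\to N_1(M)$, defined over $\QQ$, such that:
\begin{enumerate}
\item $\iota^{-1}(\NE(M))=\NE(X)$;
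\item every nef $\QQ$-divisor class on $X$ is $\iota^*D$ for a nef $\QQ$-divisor class $D$ on $M$.
\end{enumerate}
\end{definition}

This relation is transitive, and by duality it implies $\iota^{-1}(\NEbar(M))=\NEbar(X)$.

\begin{example}
If $E$ is an elliptic curve, then $\NEbar(E\times E)$ is a round cone. So if $E\times E$ is a numerical slice of $M$, then $\NEbar(M)$ has a round linear section, and the nef cone of $M$ is not polyhedral.
\end{example}

\begin{thm}\label{thm:main}
Every smooth projective variety defined over $\Qbar$ is a numerical slice of $\Mbar_{0,n}$ for all sufficiently large $n$.
\end{thm}

\begin{thm}\label{thm:undecidable}
Let $W\subseteq\ZZ$ be recursively enumerable. For all sufficiently large $n$, there are classes $\gamma_0,\gamma_1,\gamma_2\in H_2(\Mbar_{0,n},\ZZ)$ such that
\[
W=\{w\in\ZZ:\text{ a positive multiple of }\gamma_0+w\gamma_1+w^2\gamma_2\text{ is effective}\}.
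\]
In particular, for each sufficiently large fixed $n$, no algorithm decides whether an integral class lies in $\NE(\Mbar_{0,n})$.
\end{thm}

\begin{thm}\label{thm:genus}
Each $\Mbar_{0,n}$ is a numerical slice of $\Mbar_g$ for infinitely many $g$. Hence the conclusions of Theorems \ref{thm:main} and \ref{thm:undecidable} also hold on $\Mbar_g$ for infinitely many $g$.
\end{thm}

We obtain no explicit bound on $n$. Note also that Theorem \ref{thm:undecidable} concerns $\NE$ rather than its closure; we do not settle whether nefness is decidable (see \cite[Problem 10.7]{Y}).

Our starting point is Alexeev's theorem, of which we use only the following statement.

\begin{thm}[{\cite[Corollary 1.2]{A}}]\label{thm:alexeev}
For some $n$, the cone $\NEbar(\Mbar_{0,n})$ over $\CC$ is not spanned by F-curves.
\end{thm}

We amplify this failure to Theorem \ref{thm:main} in two main steps. First, we label marked points by the elements of a field $K$. We show that two rules about which cross-ratios vary force the positions of the points to respect addition and multiplication in $K$ (Section \ref{sec:circles}). One rule is imposed by pullbacks from $\Mbar_{0,4}$. Second, we construct a nef divisor that imposes the other rule, starting from any exposed ray outside the cone of F-curves (Section \ref{sec:links}). We can then write the equations of any variety in terms of nef divisors (Section \ref{sec:universality}). Theorem \ref{thm:undecidable} follows by encoding Hilbert's tenth problem in a cone of curves (Section \ref{sec:undecidability}), and we prove Theorem \ref{thm:genus} in Section \ref{sec:genus}.

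Several ideas are borrowed. Labeling marks by all the elements of a function field comes from \cite{A}, and curves with many constant cross-ratios were studied by Castravet and Tevelev \cite{CT}. Recovering a field from harmonic quadruples goes back to von Staudt and Hua, and recovering a valuation from a coloring appears in \cite{HS}. Powers of an elliptic curve were used for a different undecidability result by Poonen \cite{P}. The weights in Section \ref{sec:genus} are adapted from the argument of Fedorchuk and Mellit \cite{FM} for F-curves.

\section{Background and Notation}

Curves and cones are always taken over $\CC$. On a variety defined over $\Qbar$, every effective curve class has an effective representative over $\Qbar$, since the Chow varieties are defined over $\Qbar$. For divisor classes, we write $D\le D'$ if $D'-D$ is nef.

\subsection{Configurations}

Let $S$ be a finite set. We use the standard facts \cite{Ke} that $\mathrm{Pic}(\Mbar_{0,S})$ is generated by the boundary divisors $\Delta_I$ and that $N_1(\Mbar_{0,S})=H_2(\Mbar_{0,S},\RR)$.

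\begin{definition}
A \defn{configuration} on $S$ is a map $x:S\to\PP^1(\CC(B))$, where $B$ is a smooth connected projective curve. If $x$ takes $r\ge4$ distinct values, they define a morphism $B\to\Mbar_{0,r}$. Attaching a fixed stable curve at each value with more than one label gives a morphism $B\to\Mbar_{0,S}$, and we let $[x]$ be the pushforward of $[B]$. If $r\le3$ we set $[x]=0$. We abbreviate $D\cdot[x]$ to $D\cdot x$.
\end{definition}

The class $[x]$ does not change under $\PGL_2(\CC(B))$ or under conjugation by $\mathrm{Aut}(\CC)$. \emph{The classes $[x]$ span $\NE(\Mbar_{0,S})$.} Indeed, every irreducible curve meets the interior of some closed stratum $\prod_v\Mbar_{0,r_v}$, and its class is the sum of the classes of its projections to the factors.

Any map $\varphi:R\to S$ gives a morphism $\Mbar_{0,S}\to\Mbar_{0,R}$, by forgetting the labels outside $\varphi(R)$ and attaching fixed curves. (We take a constant map if $|\varphi(R)|\le3$.) Writing $D^\varphi$ for the pullback of $D$, we have
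\[
D^\varphi\cdot x=D\cdot(x\circ\varphi).
\]

For a \defn{quadruple} $Q\subseteq S$, let $H_Q$ be the pullback of the class of a point of $\Mbar_{0,Q}\cong\PP^1$. Then $H_Q\cdot x$ is the degree of the cross-ratio of $x(Q)$ if these four values are distinct, and is $0$ otherwise. The cross-ratios embed $\Mbar_{0,S}$ in a product of lines \cite{GHP}, so $\sum_QH_Q$ is ample.

We also use the following elementary fact. If $f\in\CC(B)$ is a fixed rational expression in $f_1,\dots,f_r$, or a root of a nonzero polynomial whose coefficients are such expressions, then $\deg f\le M\sum\deg f_i$, where $M$ depends only on the expressions.

\subsection{Labels in a field}

Let $K$ be a field of characteristic zero. A \defn{divisor over $K$} is a $\QQ$-divisor class on $\Mbar_{0,S}$ for some finite $S\subset\PP^1(K)$, identified with its pullbacks to larger sets of labels. It can be paired with any configuration $x:\PP^1(K)\to\PP^1(\CC(B))$.

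A \defn{curve field} is a finitely generated field $L$ of transcendence degree one over $\QQ$. Each embedding $\sigma:L\to\CC(B)$ is a configuration on $\PP^1(L)$. Fix a transcendental $t\in L$. By Galois invariance and the projection formula, each divisor $D$ over $L$ has a \defn{degree} $\deg_tD\in\QQ$ such that
\[
D\cdot\sigma=\deg_t(D)\,\deg\sigma(t)\qquad\text{for all }\sigma.
\]
We have $\deg_tD^g=\deg_tD$ for $g\in\PGL_2(L)$.

A quadruple in $\PP^1(K)$ is \defn{algebraic} if its cross-ratio is algebraic over $\QQ$. For $t\in K$ transcendental, put
\[
Q(t)=\{\infty,0,1,t\},\qquad Q'(t)=\{\infty,0,t,t^2\}.
\]
A \defn{shift} is a pair of the form $(gQ(t),gQ'(t))$ with $g\in\PGL_2(K)$. Equivalently, it is a pair $(Q,sQ)$, where $Q$ is not algebraic and $s\in\PGL_2(K)$ fixes two points of $Q$ and sends the third to the fourth.

\subsection{Circles and places}

Let $\CC\subseteq k\subseteq\Omega$ be fields. A \defn{circle} in $\PP^1(\Omega)$ is a $\PGL_2(\Omega)$-translate of $\PP^1(k)$. Three distinct points lie on a unique circle, and the circles through $\infty$ are the affine lines of the $k$-vector space $\Omega$.

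Given a map $x:\PP^1(K)\to\PP^1(\Omega)$, we say a quadruple $Q$ \defn{moves} if $x(Q)$ is not contained in a circle. We consider two rules for $x$:
\begin{itemize}
\item[(C)] No algebraic quadruple moves.
\item[(S)] If $(Q,Q')$ is a shift and $Q$ moves, then $Q'$ moves.
\end{itemize}
Both are invariant under changes of coordinates in the source and in the target. We say $x$ is \defn{normalized} if it fixes $\infty,0,1$. It is a \defn{place} if $x^{-1}(\Omega)$ is a valuation ring of $K$ on which $x$ is a ring homomorphism with kernel the maximal ideal.

For finite $T\subset\PP^1(K)$, let $Y_T\subseteq(\PP^1_\QQ)^T$ be the Zariski closure over $\QQ$ of the point $(f)_{f\in T}$. Every place $x$ satisfies $x|_T\in Y_T$.

\section{Maps preserving circles}\label{sec:circles}

\subsection{The two rules force a place}

\begin{prop}\label{prop:place}
Suppose $K\supseteq\Qbar$, and let $x:\PP^1(K)\to\PP^1(\Omega)$ be a normalized map satisfying \textup{(C)} and \textup{(S)}. If some quadruple moves, then $x$ is a place.
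\end{prop}

\begin{proof}
Write $a\sim b$ if $x(a)=x(b)$. A \defn{frame} is an ordered triple of pairwise inequivalent points. After changing coordinates on both sides, any frame becomes $(\infty,0,1)$ with $x$ normalized. So whatever we prove for this frame holds for all frames. Put
\[
O=x^{-1}(\Omega),\qquad A=O\cap\Qbar,\qquad N=\{u:x(u)\notin\PP^1(k)\}.
\]
Then $N$ is nonempty, and $x(\PP^1(\Qbar))\subseteq\PP^1(k)$ by (C). Call $\{a,b,c\}$ a \defn{triangle} if $\{\infty,a,b,c\}$ moves, that is, if $x(a),x(b),x(c)$ are finite and not collinear.

\smallskip
\textbf{Step 1.} \emph{If $\{a,b,c\}$ is a triangle, then so are its translate by $b-a$ and $\{b,c,b+c-a\}$.}

By an affine change in the source, assume $(a,b,c)=(0,1,u)$, and let $Q=Q(u)$. Each of the maps
\[
s_0(z)=uz,\qquad s_1(z)=\frac{z-u}{1-u},\qquad s_2(z)=1+\frac{u-1}{u}z
\]
fixes two points of $Q$ and sends the third to the fourth. Hence $(gQ,gs_i^{\pm1}Q)$ is a shift for every $g$. By (S), $gQ$ moves for all $g$ in the group $\Gamma$ generated by the $s_i$. Now $s_0s_1(s_1s_0)^{-1}$ is translation by $u$, and by symmetry $\Gamma$ contains the translations by all edge vectors of the triangle. Also $s_2s_1s_0(z)=2-z$, so $\Gamma$ contains $z\mapsto1+u-z$. The claim follows.

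\smallskip
\textbf{Step 2.} \emph{The set $A$ is an additive group, and translation by $A$ preserves $\sim$ on $\PP^1(\Qbar)$.}

We first note that
\begin{equation}\label{eq:translate}
a,b\in A,\quad a\not\sim b,\quad u\in N\quad\Longrightarrow\quad u+b-a\in N\ \text{ and }\ u+b-a\not\sim u.
\end{equation}
Indeed, $\{a,b,u\}$ is a triangle, hence so are $\{b,2b-a,u+b-a\}$ and $\{b,u,u+b-a\}$, while $x(b),x(2b-a)\in k$. Since $0\not\sim1$, the differences $b-a$ in \eqref{eq:translate} generate the same additive group $\langle A\rangle$ as $A$ does. Thus $N+\langle A\rangle=N$.

Fix $u\in N$, and let $\ell_u$ be the line through $x(u)$ and $x(u+1)$. It contains $x(u+\langle A\rangle)$ by (C). It does not contain $x(1)$, because $\{1,u,u+1\}$ is a triangle. Applying the previous paragraph in the frame $(\infty,u,u+1)$, we see that all points of $1+\langle A\rangle=\langle A\rangle$ have finite images off $\ell_u$. Therefore $A=\langle A\rangle$ and
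\begin{equation}\label{eq:parallel}
x(A)\cap\ell_u=\emptyset .
\end{equation}
If $a\not\sim b$ in $A$, then $u\not\sim u+b-a$. By \eqref{eq:translate} in the frame $(\infty,u,u+1)$, we get $c\not\sim c+b-a$ for all $c\in A$. This proves the claim, since $\PP^1(\Qbar)\setminus A$ is a single class.

\smallskip
\textbf{Step 3.} \emph{The set $A$ is a valuation ring of $\Qbar$, with maximal ideal $\mathfrak m=\{a\in A:a\sim0\}$.}

By Step 2, $\mathfrak m$ is a subgroup of $A$ and the classes in $A$ are its cosets. Let $U=A\setminus\mathfrak m$ and $a\in U$. By Step 2 in the frames $(\infty,0,a)$ and $(0,a,\infty)$, the maps $\tau(z)=z+a$ and $\tau'(z)=az/(a-z)$ preserve $\sim$ on $\PP^1(\Qbar)$. Hence so does $\tau\tau'\tau(z)=-a^2/z$, which must then exchange $\mathfrak m$ and $\PP^1(\Qbar)\setminus A$. Both of these sets are stable under negation. So for $a,b\in U$ they are exchanged by $a^2/z$, by $1/z$ and by $b^2/z$, hence by the composite $a^2b^2/z$. This map fixes $ab$, so $ab\in U$. Since $A=U\cup(U-1)$, we see that $A$ is a ring. The claim follows from the behavior of $1/z$.

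\smallskip
\textbf{Step 4.} \emph{We have $\mathfrak m=0$ and $A=\Qbar$. Moreover, for each $c\in A$ there is $m_c\in\PGL_2(k)$ such that $x(z+c)=m_c(x(z))$ for all $z\in A$.}

Let $\zeta$ be a primitive sixth root of unity. Both $\zeta$ and $1-\zeta=\zeta^{-1}$ are units of $A$, so $x(\zeta)\neq0,1,\infty$. For $v\in N$, the same statement in the frame $(\infty,0,v)$ says that $x(\zeta v)\in k\,x(v)\setminus\{0,x(v)\}$. In particular $\zeta v\in N$.

Fix $u\in N$ and put $\ell=\ell_{\zeta u}$. For $c\in A$, let $v=u+c\in N$. The line $\ell$ contains $x(\zeta v)$, and it misses $0$ by \eqref{eq:parallel}, so it misses $x(v)$. For $z\in A$, rule (C) shows that
\[
x(z),\qquad x(v),\qquad x(\zeta u+\zeta c+(1-\zeta)z)
\]
are collinear. The first of these lies on the line $k$ and the last on $\ell$. Taking $z=0,1$ shows that $\ell$ lies in the plane spanned by $k$ and $x(v)$. So projection from $x(v)$ is an isomorphism $\pi_c$ between the projective closures of $k$ and $\ell$, and
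\[
\pi_0^{-1}\pi_c(x(z))=x(z+\zeta^2c)\qquad\text{for all }z\in A.
\]
This constructs the maps $m_c$. The field $A/\mathfrak m$ is algebraically closed, hence infinite. So $m_c$ is unique, and $c\mapsto m_c$ embeds the additive group $A/\mathfrak m$ in $\PGL_2(k)$. As $k$ has characteristic zero, $\PGL_2(k)$ contains no infinite elementary abelian $p$-group. Therefore $A/\mathfrak m$ has characteristic zero, which forces $A=\Qbar$.

\smallskip
\textbf{Step 5.} \emph{We have $x(-1)=-1$.}

Step 4 holds in every frame in $\PP^1(\Qbar)$. So for each parabolic $g\in\PGL_2(\Qbar)$ there is $m(g)\in\PGL_2(k)$ with
\begin{equation}\label{eq:equivariant}
x(gz)=m(g)x(z)
\end{equation}
for all $z\in\PP^1(\Qbar)$ not fixed by $g$. Parabolic elements generate $\PGL_2(\Qbar)$, and $x$ is injective on $\PP^1(\Qbar)$. Hence $m$ extends to a homomorphism such that, for each $g$, \eqref{eq:equivariant} holds for all but finitely many $z$. The factorization
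\[
\begin{pmatrix}1&c\\0&1\end{pmatrix}=\begin{pmatrix}-3&c\\-4/c&1\end{pmatrix}\begin{pmatrix}1&0\\4/c&1\end{pmatrix}
\]
writes a translation as a product of two parabolics that send $\infty\mapsto c/4\mapsto\infty$. So \eqref{eq:equivariant} also holds at the fixed point of any parabolic, and therefore for all $g$ and $z$. For $g(z)=-z$, the map $m(g)$ is a nontrivial involution fixing $0$ and $\infty$. The claim follows.

\smallskip
\textbf{Step 6.} \emph{The map $x$ is a place.}

By Step 5 in an arbitrary frame, $x$ preserves every harmonic quadruple that contains a frame. In particular, for $a\not\sim b$ in $O$, it commutes with the operations $(a+b)/2$ and $2a-b$. If $a\sim b$, choose $c\in O$ with $c\not\sim a$, and put $q=2\cdot\frac{b+c}2-a$. Then
\[
\frac{a+b}2=\frac{(2a-c)+q}2,\qquad 2a-b=2\cdot\frac{a+c}2-q,
\]
and each operation used here is applied to two inequivalent points. So $x$ commutes with both operations on all of $O$. Hence $O$ is a $2$-divisible group and $x$ is additive on it.

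The pair $\{a,-a\}$ is harmonic with $\{1,a^2\}$. Thus $x(a^2)=x(a)^2$ for $a\in O$ with $x(a)\ne0,\pm1$, and for all $a\in O$ after translating by an integer. It follows that $O$ is a ring and $x|_O$ is a homomorphism. Finally, $\{1,-1\}$ is harmonic with $\{a,1/a\}$, so $x(1/a)=0$ for $a\notin O$.
\end{proof}

\subsection{Propagating from a finite set}

We next show that, once a suitable finite set of points is in position, rule (C) alone determines the rest. Let $K_0=\QQ(y_1,y_2)$.

\begin{prop}\label{prop:seed}
There is a finite set $T_0\subset\PP^1(K_0)$, containing $\infty,0,1,y_1,y_2$, with the following property. If $x:\PP^1(K_0)\to\PP^1(\Omega)$ satisfies \textup{(C)} and agrees on $T_0$ with a place $\beta$ such that $\beta(y_1)\notin\PP^1(k)$, then $x=\beta$.
\end{prop}

\begin{proof}
Let $T_0$ consist of the points $[w]$, for nonzero $w\in\ZZ[y_1,y_2]^2$ with degree at most $3$ in each variable and largest coefficient $\|w\|\le45$ in absolute value, together with their images under $y_2\mapsto1/y_2$. By this symmetry we may assume that $\beta$ is finite on $R=\QQ[y_1,y_2]$. Its kernel on $R$ is a prime of height at most one, hence principal. So every point is $[w]$ for some $w\in R^2$ with $\beta w\ne0$. Call a point \defn{correct} if $x$ and $\beta$ agree there, and let
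\[
\Lambda=\{(b_1+b_2y_1,\ b_3+b_4y_1):b_i\in\{0,1,2\}\}.
\]

\textbf{Claim.} \emph{Let $w,e_0\in R^2$ and $q\in R$, with $\beta w\ne0$ and $\beta q\neq0$. Let $J$ be a set of three nonzero integers. Suppose $[w-je]$ is correct whenever $j\in J$, $e\in e_0+q\Lambda$ and $\beta(w-je)\ne0$. Then $[w]$ is correct.}

Suppose not. Then there is a linear form $\pi:\Omega^2\to\Omega$ that vanishes on the point $x([w])$ and has $\pi(\beta w)=1$. Consider $e$ with $\det(\beta w,\beta e)\ne0$. The points $[w]$ and $[w-je]$, $j\in J$, form an algebraic quadruple, and the last three have the distinct images $[\beta w-j\beta e]$. By (C), $x([w])=[\lambda\beta w+\beta e]$ for some $\lambda\in k$, so $\pi(\beta e)\in k$.

Thus each of the $81$ choices of $(b_i)$ satisfies $\det(\beta w,\beta e)=0$ or $\pi(\beta e)\in k$. Each condition defines a proper affine subspace of $\QQ^4$; for the second, we use $\beta(y_1)\notin k$. Such a subspace contains at most $27$ of the choices. This contradiction proves the Claim.

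\smallskip
\textbf{Case 1.} Suppose $w$ has degree at most $3$ in each variable. We may assume it has integer coefficients, and we use induction on $\|w\|$. If $\|w\|>45$, let $e_0$ be $w/6$ with its coefficients rounded to the nearest integers, $q=1$ and $J=\{1,2,3\}$. Then $\|w-je\|\le\frac56\|w\|+\frac{15}2<\|w\|$, and the Claim applies.

\smallskip
\textbf{Case 2.} For general $w$, we use induction on $\sum_i\max(3,\deg_{y_i}w)$. Suppose $\deg_{y_i}w\ge4$. Choose $J$ not containing $\beta(y_i)$, and put $q=\prod_{j\in J}(y_i-j)$. By Lagrange interpolation, choose $e_0$ of degree at most $2$ in $y_i$ such that $je_0$ agrees with $w$ at $y_i=j$ for each $j\in J$. Then $w-je$ is divisible by $y_i-j$. The quotient precedes $w$ in the induction, so the Claim applies.
\end{proof}

\subsection{From rules to inequalities}

Fix $\mu\ge1$. For finite sets $\mathcal C$ of algebraic quadruples and $\mathcal S$ of shifts, define the \defn{defect} of a configuration $x$ to be
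\[
\mathrm{def}_{\mathcal C,\mathcal S}(x)=\sum_{Q\in\mathcal C}H_Q\cdot x+\sum_{(Q,Q')\in\mathcal S}\max\big(0,(H_Q-\mu H_{Q'})\cdot x\big).
\]

\begin{lemma}\label{lem:compact}
Let $K$ be countable, $t\in K$ transcendental, $T\subset\PP^1(K)$ finite, and $\Phi\subseteq(\PP^1_\QQ)^T$ constructible. Suppose that, for all $\CC\subseteq k\subseteq\Omega$, every normalized map $x$ that satisfies \textup{(C)} and \textup{(S)} and moves $Q(t)$ has $x|_T\in\Phi$. Then there are $\mathcal C$, $\mathcal S$ and $c>0$ such that every normalized configuration $x$ with
\[
\mathrm{def}_{\mathcal C,\mathcal S}(x)<c\,H_{Q(t)}\cdot x
\]
has $x|_T\in\Phi$. If the hypothesis holds without \textup{(S)}, we may take $\mathcal S=\emptyset$.
\end{lemma}

\begin{proof}
Suppose not, and exhaust the algebraic quadruples and the shifts by increasing finite sets $\mathcal C_\nu$ and $\mathcal S_\nu$. We obtain normalized configurations $x_\nu$, on curves $B_\nu$, with $x_\nu|_T\notin\Phi$ and $\mathrm{def}_{\mathcal C_\nu,\mathcal S_\nu}(x_\nu)<d_\nu/\nu$, where $d_\nu=H_{Q(t)}\cdot x_\nu$.

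Let $\Omega$ be the ultraproduct of the fields $\CC(B_\nu)$ along a nonprincipal ultrafilter. Let $k\subset\Omega$ be the subfield of sequences $(f_\nu)$ with $\deg f_\nu/d_\nu\to0$ along the ultrafilter. The $x_\nu$ define a normalized map $x:\PP^1(K)\to\PP^1(\Omega)$ with $x|_T\notin\Phi$. A quadruple $Q$ moves exactly when $(H_Q\cdot x_\nu)/d_\nu$ does not tend to $0$. So $x$ moves $Q(t)$ and satisfies (C) and (S), a contradiction. The last assertion is proved in the same way.
\end{proof}

By Proposition \ref{prop:place}, the lemma applies with $\Phi=Y_T$ whenever $K\supseteq\Qbar$. Note that a configuration with $H_{Q(t)}\cdot x>0$ can always be normalized.

\section{A nef divisor imposing shifts}\label{sec:links}

\begin{definition}
A \defn{link} with \defn{constant} $\mu\geq1$ consists of a curve field $L$, a transcendental $t\in L$, and a nef divisor $D$ over $L$ such that
\[
H_{Q(t)}\le D+\mu H_{Q'(t)}.
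\]
Its \defn{error} is $\deg_tD$.
\end{definition}

A link bounds the contribution of a shift to the defect by a nef divisor. If its error is zero, that divisor vanishes on field embeddings.

\begin{strategy}
We first construct links with a fixed constant and arbitrarily small error. We then combine finitely many of them into a divisor whose degree, relative to $H_{Q(t)}$, is smallest on field embeddings. Subtracting this minimum gives a link with error zero.
\end{strategy}

\subsection{Links with small error}

\begin{prop}\label{prop:approx}
There is a $\mu$ for which there exist links with constant $\mu$ and arbitrarily small error.
\end{prop}

\begin{proof}
A closed pointed cone is the closed convex hull of its exposed rays \cite[Theorem 18.7]{R}. So, by Theorem \ref{thm:alexeev}, some $\NEbar(\Mbar_{0,R})$ has an exposed ray $\RR_{\ge0}\gamma$ outside the cone of F-curves. Let $D_0$ be a nef $\RR$-divisor vanishing on exactly this ray.

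An extremal ray of the closure of a cone is a limit of rays in any generating set. Hence there are configurations $z_\nu$, with values in curve fields $L_\nu$, whose classes converge to $\gamma$ after rescaling. We may assume that all $z_\nu$ have the same fibers. They take at least five values, since otherwise $\gamma$ would be proportional to an F-curve.

Choose a quadruple $Q$ with $H_Q\cdot\gamma>0$, and enlarge it to a set $P$ of five labels with distinct values. At most one quadruple in $P$ has degree zero on $\gamma$, because the cross-ratios of any two of them determine the others as fixed rational expressions. So we may write $P=\{p,q,a,b,c\}$ in such a way that the three quadruples containing $p$ and $q$ all have positive degree on $\gamma$. For each such quadruple $Q'$, the class $D_0+H_{Q'}$ is ample by Kleiman's criterion. Thus there is an integer $\mu_0\geq 1$ with
\begin{equation}\label{eq:three}
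H_Q\le\mu_0(D_0+H_{Q'})\qquad\text{whenever }\{p,q\}\subset Q,Q'\subset P.
\end{equation}
This remains true when $D_0$ is replaced by a $\QQ$-divisor $D_1\ge D_0$, and we can make $D_1\cdot\gamma$ as small as we like.

Choose coordinates in which $z_\nu(p,q,a,b,c)=(\infty,0,1,t,s)$, and let $D_2=D_1^{z_\nu}$, a nef divisor over $L_\nu$. For large $\nu$, the degree $\deg_tD_2$ is close to $(D_1\cdot\gamma)/(H_{\{p,q,a,b\}}\cdot\gamma)$, so it is arbitrarily small. The maps $g_1(z)=ts/z$ and $g_2(z)=tz$ preserve $\{\infty,0\}$, and they send $\{1,t,s\}$ to $\{ts,s,t\}$ and $\{t,t^2,ts\}$ respectively. Writing $H(u,v)=H_{\{\infty,0,u,v\}}$, we deduce from \eqref{eq:three} that
\begin{align*}
H(1,t)&\le\mu_0\big(D_2+H(t,s)\big),\\
H(t,s)&\le\mu_0\big(D_2^{g_1}+H(t,ts)\big),\\
H(t,ts)&\le\mu_0\big(D_2^{g_2}+H(t,t^2)\big).
\end{align*}
Hence $\mu_0^3(D_2+D_2^{g_1}+D_2^{g_2})$ is a link with constant $\mu_0^3$ and error $3\mu_0^3\deg_tD_2$.
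\end{proof}

\subsection{Removing the error}

The auxiliary labels of a link could move in a family on which no minimum is attained. We prevent this by making all of them rational functions of two labels, to which Proposition \ref{prop:seed} applies.

\begin{lemma}\label{lem:special}
Let $K'$ be a finite extension of $K_0=\QQ(y_1,y_2)$. There is a place $\rho$ of $K'$ onto a curve field $L$, finite and nonzero on any given finite subset of $K'\setminus\{0\}$, such that $L=\QQ(\rho y_1,\rho y_2)$ and $[L:\QQ(\rho y_1)]=[L:\QQ(\rho y_2)]<\infty$.
\end{lemma}

\begin{proof}
Write $K'=K_0(\theta)$, where $\theta$ has monic minimal polynomial $P\in\QQ[y_1,y_2][\Theta]$ of degree $m$. Fix $N$ larger than the total degree of $P$. For $r\in\ZZ$, the polynomial $P(y_1,y_2,y_1^N+y_2^N+r)$ has leading form $(y_1^N+y_2^N)^m$. So any irreducible factor $h_r$ has the same degree in $y_1$ as in $y_2$. The ideals $(h_r,\ \theta-y_1^N-y_2^N-r)$ are distinct height one primes of $\QQ[y_1,y_2,\theta]$, with residue fields $\mathrm{Frac}(\QQ[y_1,y_2]/(h_r))$. For all but finitely many $r$, the local ring is a discrete valuation ring in which the given elements are units.
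\end{proof}

\begin{thm}\label{thm:link}
There exists a link with constant $1$ and error $0$.
\end{thm}

\begin{proof}
Let $\mu$ be as in Proposition \ref{prop:approx} and $T_0$ as in Proposition \ref{prop:seed}.

\smallskip
\textbf{Step 1: imposing the rules on $T_0$.} Apply Proposition \ref{prop:place} and Lemma \ref{lem:compact} to $\Qbar(y_1,y_2)$. We obtain $\mathcal C$, $\mathcal S$ and a rational $c>0$ such that, for normalized configurations,
\begin{equation}\label{eq:step1}
\mathrm{def}_{\mathcal C,\mathcal S}(x)<c\,H_{Q(y_1)}\cdot x\quad\Longrightarrow\quad x|_{T_0}\in Y_{T_0}.
\end{equation}
Write the shifts in $\mathcal S$ as $(g_jQ(t_j),g_jQ'(t_j))$ for $j=1,\dots,m$. Let $b$ bound the degrees of the numerators and denominators of the $t_j$. \emph{Only now} choose a link $(L_0,t_0,D)$, with constant $\mu$ and error $\epsilon$ satisfying $2bm\epsilon\le c/2$.

For each $j$, choose an embedding $\sigma_j:L_0\to\overline{K_0}$ with $\sigma_j(t_0)=t_j$. Let $K'$ be a finite extension of $K_0$ containing the fields $\sigma_j(L_0)$, the entries of the $g_j$, the coefficients of the $t_j$, and the points occurring in $\mathcal C$. Choose $\rho$ and $L$ by Lemma \ref{lem:special}, so that each $g_j$ specializes to an invertible matrix and the numerator and denominator of each $t_j$ are units. Put $t=\rho y_1$, and consider the nef divisor
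\[
E=\sum_{Q\in\mathcal C}H_Q^\rho+\sum_{j=1}^mD^{\rho g_j\sigma_j}
\]
over $L$. The first sum has degree zero. The place $\rho\sigma_j$ of $L_0$ either has algebraic values or is an embedding, and $\deg\rho(t_j)\le2b\deg t$. Hence
\[
\eta:=\deg_tE\le2bm\epsilon\le c/2 .
\]
For a configuration $x$ on $\PP^1(L)$, write $d(x)=H_{Q(t)}\cdot x$. The definition of a link gives $\mathrm{def}_{\mathcal C,\mathcal S}(x\rho)\le E\cdot x$. So by \eqref{eq:step1}, if $x$ is normalized,
\begin{equation}\label{eq:step1b}
E\cdot x<c\,d(x)\quad\Longrightarrow\quad(x\rho)|_{T_0}\in Y_{T_0}.
\end{equation}

\textbf{Step 2: fixing the remaining labels.} Suppose a normalized map $x:\PP^1(L)\to\PP^1(\Omega)$ satisfies (C), moves $Q(t)$, and has $(x\rho)|_{T_0}\in Y_{T_0}$. We claim that $x$ is a field embedding.

The projection $Y_{T_0}\to\PP^1\times\PP^1$ given by $(y_1,y_2)$ is an isomorphism outside finitely many closed points, and $x(t)$ is transcendental. So $x\rho$ agrees on $T_0$ with a place $\beta$ of $K_0$. A place sends an algebraic quadruple to an algebraic quadruple or to at most three points, so $x\rho$ satisfies (C). By Proposition \ref{prop:seed}, $x\rho=\beta$ on $\PP^1(K_0)$. In particular, $\beta$ kills the irreducible polynomial relating $\rho y_1$ and $\rho y_2$. Since $\beta(y_1)$ is transcendental, it follows that $\beta=\sigma\rho$ for an embedding $\sigma$ of $L$. As $\rho$ maps $\PP^1(K_0)$ onto $\PP^1(L)$, we get $x=\sigma$.

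Let $T\subset\PP^1(L)$ be a finite set containing $\rho(T_0)$, $t^2$ and the labels of $E$. Apply Lemma \ref{lem:compact}, without (S), to the constructible condition ``$(x\rho)|_{T_0}\notin Y_{T_0}$ or $x|_T\in Y_T$.'' We obtain a sum $E'$ of classes $H_Q$ of algebraic quadruples, and a rational $c'>0$. Together with \eqref{eq:step1b}, this gives
\begin{equation}\label{eq:step2}
E\cdot x<c\,d(x)\ \text{ and }\ E'\cdot x<c'd(x)\quad\Longrightarrow\quad x|_T\in Y_T.
\end{equation}
Here $Y_T$ is a curve over $\QQ$ with function field $L$, and $x(t)$ is nonconstant. So in this situation $x$ agrees on $T$ with an embedding of $L$.

\smallskip
\textbf{Step 3: subtracting the minimum.} Put
\[
G=\frac2c\big(E-\eta H_{Q(t)}\big)+\frac2{c'}E'.
\]
Then $\deg_tG=0$. If either inequality in \eqref{eq:step2} fails for a configuration $x$, then $G\cdot x\ge d(x)$, because $\eta\le c/2$. If both hold, then $E\cdot x=\eta\,d(x)$ and $H_{Q'(t)}\cdot x=d(x)$. In all cases,
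\[
G\cdot x\ge0\qquad\text{and}\qquad(G+H_{Q'(t)}-H_{Q(t)})\cdot x\ge0.
\]
Since configurations span the cone of curves, $(L,t,G)$ is the required link.
\end{proof}

\section{Universality}\label{sec:universality}

We need one general fact about lifting curves. Let $X$ be smooth and projective. Let $\pi:\widetilde X\to X$ be a generically finite surjection from a normal projective variety. Assume that the extension of function fields is Galois, and that its group $\Gamma$ acts on $\widetilde X$.

\begin{lemma}\label{lem:lift}
There is a linear map $s:N_1(X)\to N_1(\widetilde X)$, defined over $\QQ$, with $\pi_*s=\mathrm{id}$ and $s(\NE(X))\subseteq\NE(\widetilde X)$.
\end{lemma}

\begin{proof}
Let $V=N_1(\widetilde X)^\Gamma=N_1(\widetilde X/\Gamma)$, and let $s_0:N_1(X)\to V$ be any rational linear section of $\pi_*$. The morphism $\widetilde X/\Gamma\to X$ is birational. By the negativity lemma, a divisor that is trivial on all curves contracted by this morphism is a pullback. Hence $\ker(\pi_*|_V)$ has a basis $\beta_1,\dots,\beta_r$ of effective rational classes.

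Fix ample divisors $H$ on $X$ and $\widetilde H$ on $\widetilde X$, the latter invariant. There is an $M_1$ such that each curve $C\subseteq X$ has an effective lift $\widetilde C\in V$ with $\pi_*\widetilde C=[C]$ and $\widetilde H\cdot\widetilde C\le M_1H\cdot C$. To see this, use Noetherian induction. Given a subvariety $Z\subseteq X$, choose a subvariety $\widetilde Z$ generically finite over it. A multiple of $\pi^*H$ minus $\widetilde H$ is effective on $\widetilde Z$. This bounds the lifts of all curves in $Z$ that are not contained in a fixed proper closed subset, and we then average over $\Gamma$.

It follows that $s_0[C]-\widetilde C=\sum a_j\beta_j$ with $|a_j|\le M_2H\cdot C$, for an integer $M_2$ independent of $C$. We take $s(\gamma)=s_0(\gamma)+M_2(H\cdot\gamma)\sum\beta_j$.
\end{proof}

\begin{MainThm}
Every smooth projective variety $X$ defined over $\Qbar$ is a numerical slice of $\Mbar_{0,n}$ for all sufficiently large $n$.
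\end{MainThm}

\begin{proof}
Attaching and forgetful maps show that $\Mbar_{0,n}$ is a numerical slice of $\Mbar_{0,n+1}$, so it suffices to find one $n$. We may assume $\dim X>0$.

\smallskip
\textbf{Step 1: degrees as cross-ratios.} Choose very ample line bundles $L_i$ forming a basis of $N^1(X)$, with nondegenerate embeddings $X\subseteq\PP^{N_i}$. The finite map $(\PP^1)^{N_i}\to\mathrm{Sym}^{N_i}\PP^1=\PP^{N_i}$ pulls $\cO(1)$ back to $\cO(1,\dots,1)$. Let $X'\subseteq\prod_i(\PP^1)^{N_i}$ be a component of the preimage of $X\subseteq\prod_i\PP^{N_i}$ that dominates $X$. Its coordinates $r_{ia}\in K=\Qbar(X')$ are nonconstant, and $L_i$ pulls back to $\sum_ar_{ia}^*\cO(1)$.

Let $T=\{\infty,0,1\}\cup\{r_{ia}\}$. For any finite set of labels $S\supseteq T$, define $p:N_1(\Mbar_{0,S})\to N_1(X)$ by
\[
L_i\cdot p(\beta)=\sum_aH_{Q(r_{ia})}\cdot\beta .
\]
If a normalized configuration has $x|_T\in Y_T$, then the functions $x(r_{ia})$ map $B$ into a Galois conjugate of $X'$. Conjugating back preserves their degrees, so $p[x]\in\NE(X)$.

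\smallskip
\textbf{Step 2: a nef divisor imposing the equations of $X'$.} Apply Lemma \ref{lem:compact} to $K$, with $\mu=1$ and $\Phi=Y_T$, for each $t=r_{ia}$. Let $\mathcal C$ and $\mathcal S$ be the unions of the resulting sets. Let $(L,t_0,G)$ be the link of Theorem \ref{thm:link}. For each shift $(g_jQ(t_j),g_jQ'(t_j))$ in $\mathcal S$, choose $\sigma_j:L\to\overline K$ with $\sigma_j(t_0)=t_j$. Put
\[
E=\sum_{Q\in\mathcal C}H_Q+\sum_jG^{g_j\sigma_j}.
\]
This is a nef divisor on $\Mbar_{0,S}$, where $T\subseteq S\subset\PP^1(\widetilde K)$ for a finite Galois extension $\widetilde K$ of $\Qbar(X)$ containing $K$ and the fields $\sigma_j(L)$. It bounds the defect. So there is an $M$ such that every configuration satisfies
\begin{equation}\label{eq:dichotomy}
p[x]\in\NE(X)\qquad\text{or}\qquad\|p[x]\|\le M\,E\cdot x,
\end{equation}
for a fixed norm on $N_1(X)$. Indeed, if $x$ cannot be normalized to have $x|_T\in Y_T$, then each $H_{Q(r_{ia})}\cdot x$ is at most a fixed multiple of the defect.

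\smallskip
\textbf{Step 3: the linear section.} The labels $S$ define a rational map to $\Mbar_{0,S}$ from any model of $\widetilde K$. Choose a Galois-equivariant normal projective model $\widetilde X$ that maps to $X'$ and on which this is a morphism $f$. Write $\pi:\widetilde X\to X$ for the induced map. Then $pf_*=\pi_*$.

Moreover, $f^*E$ is numerically trivial. Indeed, the cross-ratios of the quadruples in $\mathcal C$ are constant on $\widetilde X$. The labels of $G^{g_j\sigma_j}$ map $\widetilde X$ onto a curve defined by an embedding of $L$, and $G$ has degree zero on that curve.

Let $\iota=f_*s$, with $s$ as in Lemma \ref{lem:lift}. Then
\[
p\iota=\mathrm{id},\qquad E\cdot\iota(\gamma)=0\ \text{ for all }\gamma,\qquad\iota(\NE(X))\subseteq\NE(\Mbar_{0,S}).
\]
Suppose $\iota(\gamma)$ is a positive combination of classes $[x]$. Each of them has $E\cdot x=0$, so $p[x]\in\NE(X)$ by \eqref{eq:dichotomy}. Thus $\gamma=p\iota(\gamma)\in\NE(X)$. Finally, let $D$ be nef on $X$. By \eqref{eq:dichotomy}, the class $p^*D+M'E$ is nef for $M'\gg0$, and $\iota^*$ sends it to $D$.
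\end{proof}

\section{Undecidability}\label{sec:undecidability}

By Theorem \ref{thm:main}, it is enough to encode $W$ in the cone of curves of one smooth variety over $\Qbar$.

\subsection{Cones of multidegrees}

\begin{lemma}\label{lem:degree}
Let $Z$ be a projective scheme over $\Qbar$ with $\QQ$-line bundles $L_1,\dots,L_r$, one of which is ample. Let $\mathcal N\subseteq\RR^r$ be the cone spanned by the multidegrees of the curves in $Z$. Then there are a smooth projective variety $X$ over $\Qbar$ and an injective rational linear map $\iota:\RR^r\to N_1(X)$ with $\iota^{-1}(\NE(X))=\mathcal N$.
\end{lemma}

\begin{proof}
After a rational change of basis, all $L_i$ are very ample. They embed $Z$ in a product $Y$ of $r$ projective spaces, with $N_1(Y)=\RR^r$. Let $m=\dim Y+1$, and choose a very ample $A$ on $Y$ with $I_Z\otimes A$ globally generated. Let $P$ be the bundle of one-dimensional quotients of $\cO\oplus A^{\oplus2m}$, and identify $Y$ with the section given by the quotient $\cO$. The class $\xi=\cO_P(1)$ is nef, and the curves on which it vanishes are exactly those in $Y$.

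Let $X$ be the intersection of $m$ general divisors in the ample system $|\xi+A|$ that contain $Z$. Then $X\cap Y=Z$ as sets. By Bertini's theorem, $X$ is smooth away from $Z$. Along $Y$, the normal derivatives of the equations form a general $m\times2m$ matrix of sections of $A^{\otimes2}$, which has rank $m$ everywhere. So $X$ and the intermediate intersections are smooth. Since $\dim X\ge3$, the Lefschetz theorem gives $N_1(X)=N_1(P)$. We let $\iota$ be the inclusion of $N_1(Y)=\xi^\perp$.
\end{proof}

\subsection{Curves from integer solutions}

By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Ma}, $W$ is the set of values of $x_1$ on the integer solutions of some equation $F(x_1,\dots,x_l)=0$. Homogenize $F$ with a variable $x_0$. For each $i=1,\dots,l$, add three new variables and the equation
\[
u_i^2+v_i^2+w_i^2=28x_i^2+x_0^2 .
\]
These equations define a closed subset $\Sigma\subseteq\PP^m$ over $\QQ$. By Legendre's three-square theorem, $28x^2+1$ is a sum of three squares for every integer $x$, whereas $28$ is not a sum of three rational squares. Hence:
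\begin{itemize}
\item $w\in W$ if and only if $\Sigma$ has an integer point $(1,w,\dots)$;
\item $\Sigma$ has no rational point with $x_0=0$.
\end{itemize}

Let $E$ be an elliptic curve over $\QQ$ without complex multiplication, and let $P_0,\dots,P_m:E^{m+1}\to E$ be the projections. For primitive $x\in\ZZ^{m+1}$, let $E_x\subset E^{m+1}$ be the image of $e\mapsto(x_0e,\dots,x_me)$. These are all the elliptic curves through the origin. For a curve $C$ mapping to $E^{m+1}$, let $q(C)=(q_{00},q_{01},q_{11})$ be the coefficients of the positive semidefinite form
\[
\deg(aP_0+bP_1)=q_{00}a^2+2q_{01}ab+q_{11}b^2 .
\]
Each $q_{ij}$ is the degree of a $\QQ$-line bundle, and $q(E_x)=(x_0^2,x_0x_1,x_1^2)$.

Fix a nonzero $\tau\in H^1(E,\cO)$. The classes $P_i^*\tau$ define an extension of $\cO$ by $\cO^{m+1}$ on $E^{m+1}$. Pushing it out to $\mathcal Q=\cO^{m+1}/\cO_\Sigma(-1)$ gives an extension
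\[
0\to\mathcal Q\to\mathcal W\to\cO\to0
\]
on $E^{m+1}\times\Sigma$. Let $\PP(\mathcal W)$ be the bundle of lines in $\mathcal W$, and let $H=\PP(\mathcal Q)$ be its divisor at infinity. The extension splits over $\{0\}\times\Sigma$, which gives a section $o:\Sigma\to\PP(\mathcal W)\setminus H$. Let $Z_1$ be the blow-up of $\PP(\mathcal W)$ along $o(\Sigma)$. For a curve $C\subseteq Z_1$, let $u(C)$, $h(C)$ and $e(C)$ be its degrees on $\cO_\Sigma(1)$, on $H$ and on the exceptional divisor.

\begin{lemma}\label{lem:curves}
If an irreducible curve $C\subseteq Z_1$ has $u(C)=0$, then $h(C)\ge0$. The curves with $u=h=0$ and $e>0$ are exactly the lifts of the curves $E_x$ through $o([x])$, one for each $[x]\in\Sigma(\QQ)$, and they have $e=1$.
\end{lemma}

\begin{proof}
If $u(C)=0$, then $C$ lies over a point $z\in\Sigma$. There $\mathcal W$ is an extension of trivial bundles, so $H$ is nef.

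Suppose also that $h(C)=0$ and $e(C)>0$. Then the image of $C$ in $\PP(\mathcal W)$ is a curve through $o(z)$. It is not contained in $H$, so it is disjoint from $H$. Hence it is not contracted in $E^{m+1}$, and the extension splits on the normalization of $C$. This means that the classes $P_i^*\tau$ on the normalization are proportional to the coordinates $z_i$. By complex conjugation in $H^1$, the forms $P_i^*\omega$ are proportional to the $\bar z_i$, where $\omega$ is a nonzero holomorphic form on $E$. So the image of $C$ in $E^{m+1}$ has constant tangent direction $\bar z$ and contains the origin. It is therefore some $E_x$, with $[x]=\bar z=z$.

Conversely, for $z=[x]$ the extension splits on $E_x$, since $P_i^*\tau=x_i\tau$ there. The part of $\PP(\mathcal W)\setminus H$ over $E_x\times\{z\}$ is then $E_x\times\mathbb A^m$. Its complete curves are the constant sections, and exactly one of them passes through $o(z)$.
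\end{proof}

\subsection{Main proof}

A solution of $F=0$ may be arbitrarily large, so we need a class to which it can contribute with arbitrarily small weight. We use Mumford's example \cite[Example I.10.6]{H}: a ruled surface $Z_3$, with fiber class $f$ and a class $\xi$, such that $\xi^2=0$, $\xi\cdot f=1$, and $\xi\cdot C>0$ for \emph{every} curve $C$. The class $\xi+\epsilon f$ is ample for all $\epsilon>0$.

We may take $Z_3$ over $\Qbar$. Indeed, it suffices to projectivize a stable rank two bundle with trivial determinant, on a curve of genus two, whose Narasimhan--Seshadri representation has dense image in $SU(2)$. The moduli space of stable bundles is a threefold. The bundles without dense image lie on finitely many points (binary polyhedral image) and curves (direct images from \'etale double covers), so some $\Qbar$-point avoids them.

\begin{UndThm}
For all sufficiently large $n$, there are integral classes $\gamma_0,\gamma_1,\gamma_2$ on $\Mbar_{0,n}$ such that $\gamma_0+w\gamma_1+w^2\gamma_2$ has an effective multiple if and only if $w\in W$.
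\end{UndThm}

\begin{proof}
Let $Z$ be the disjoint union of $Z_1$, $Z_2=E\times E$, $Z_3$ and $Z_4=\PP^1$. We define eight $\QQ$-line bundles on $Z$ by their degrees on curves, as follows.
\[
\begin{array}{c|cccccc}
 & u & h & (q_{00},q_{01},q_{11}) & \delta & b & a\\\hline
Z_1 & u & h & q & q_{00}-2e & 0 & \text{any ample class}\\
Z_2 & 0 & 0 & q & 0 & 0 & q_{00}+q_{11}\\
Z_3 & 0 & 0 & 0 & \xi & f & \xi+f\\
Z_4 & 0 & 0 & 0 & 0 & 0 & \cO(1)
\end{array}
\]
The last bundle is ample. Let $\mathcal N\subset\RR^8$ be the cone of multidegrees. We claim that
\[
v_w=\big(0,\ 0,\ (1,w,w^2),\ 0,\ 1,\ 3+w^2\big)
\]
lies in $\mathcal N$ if and only if $w\in W$.

Suppose $v_w$ is a positive combination of multidegrees of irreducible curves. Each of these curves has $u=0$, and then $h=0$ by Lemma \ref{lem:curves}. Since $(1,w,w^2)$ is a semidefinite form of rank one, each has $q$ proportional to $(1,w,w^2)$. Since $b=1$, one of the curves lies in $Z_3$, and it has $\delta>0$. So another has $\delta<0$. That curve lies in $Z_1$ and has $e>0$. By Lemma \ref{lem:curves} it lifts some $E_x$ with $[x]\in\Sigma(\QQ)$ and $x_0^2-2<0$. As $x_0\ne0$, we may assume $x_0=1$. Then $x_1=w$, so $w\in W$.

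Conversely, let $x=(1,w,\dots)$ be an integer point of $\Sigma$, and let $C_x\subseteq Z_1$ be the lift of $E_x$. Let $C_w\subset Z_2$ be the graph of multiplication by $w$. For small rational $\epsilon>0$, the class
\[
\epsilon C_x+(1-\epsilon)C_w+(\xi+\epsilon f)
\]
is effective. It agrees with $v_w$ in the first seven coordinates and has $a<3+w^2$. Adding a multiple of $Z_4$ gives $v_w$, which proves the claim.

By Lemma \ref{lem:degree} and Theorem \ref{thm:main}, $\mathcal N$ is the preimage of $\NE(\Mbar_{0,n})$ under a rational linear map. The image of $v_w$ is a quadratic polynomial in $w$, and we clear denominators. A rational class lies in $\NE$ exactly when it has an effective multiple, so the proof is complete. Taking $W$ not recursive gives the last assertion of the theorem.
\end{proof}

\section{Higher genus}\label{sec:genus}

A \defn{rational family} in $\Mbar_g$, for $g\geq 3$, is obtained from a configuration of distinct points $v$ by attaching at each $v$ a fixed curve of genus $w_v>0$, where $\sum w_v=g$. Up to numerical equivalence, these families span the image of the cone of curves of $\Mbar_{0,g}$ under the map that attaches $g$ fixed elliptic tails. We use the following result, in these terms.

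\begin{thm}[{\cite[Theorems 0.3 and 0.7]{GKM}}]\label{thm:GKM}
If a $\QQ$-divisor on $\Mbar_g$ is nonnegative on all rational families, then some nef $\QQ$-divisor on $\Mbar_g$ has the same degrees on them.
\end{thm}

We also need a counterpart for $\NE$. Let $\varphi(i)=i(g-i)$ and $\Theta=-\sum_{i=1}^{\lfloor g/2\rfloor}\varphi(i)\delta_i$. The classes $\lambda$, $\dirr$ and $\Theta$ vanish on rational families.

\begin{lemma}\label{lem:flag}
If $\lambda$, $\dirr$ and $\Theta$ vanish on a class in $\NE(\Mbar_g)$, then it is a nonnegative combination of rational families.
\end{lemma}

\begin{proof}
Normalizing nodes, we write the class as a positive combination of families in which one generically smooth pointed curve of genus $h$ moves and the rest is fixed. Its marked points fall into \defn{groups}, one for each connected piece of the fixed part; the two branches of a self-node form a group. Call a point $c$ \defn{simple} if it is alone in its group, and let $w_c$ be the genus attached to it. Let $\psi_c$ and $\Delta_I\ge0$ denote the degrees of the family on the cotangent classes and on the divisors where the points of $I$ lie on a rational tail.

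Since $\lambda$ is nef, it vanishes on each family. So we may assume that the underlying unpointed curve is constant. Then
\[
-\dirr=\sum_{c\text{ not simple}}\psi_c-\sum_{I\text{ divides some group}}\Delta_I .
\]
If $h\ge1$, then $\psi_c\ge\sum_{I\ni c}\Delta_I$. If $h=0$, we sum the relation $\psi_a+\psi_b=\sum_{a\in I,\,b\notin I}\Delta_I$ around a cycle through each group. In both cases $-\dirr\ge0$, so $\dirr$ vanishes on each family.

Consider a family that is not rational. We claim that its separating degenerations arise from sets $I$ of simple points, and that $\psi_c\ge\sum_{I\ni c}\Delta_I$ for simple $c$, summing over such sets.

\textbf{Case 1.} If $h\ge1$, then $\dirr=0$ forces each $I$ with $\Delta_I>0$ to contain at most one point that is not simple. The claim follows.

\textbf{Case 2.} If $h=0$, then some group contains two points $a,b$, and $\dirr=0$ forces each $I$ with $\Delta_I>0$ to divide at most one group. If $a',b'$ lie in a second group, the cross-ratio of $a,b,a',b'$ omits a boundary value, so it is constant. Hence no such $I$ separates $\{a,b\}$ from $\{a',b'\}$. The claim follows, since $\psi_c=\sum_{c\in I;\,a,b\notin I}\Delta_I$.

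Thus $\Theta=\sum_c\varphi(w_c)\psi_c-\sum_I\varphi(\sum_{c\in I}w_c)\Delta_I$, with sums over simple points and sets of them. Since $\varphi$ is strictly subadditive, $\Theta\ge0$, with equality only if all these $\psi_c$ and $\Delta_I$ vanish. As the total degree of $\Theta$ is zero, equality holds. Then $\lambda$, $\dirr$ and all $\delta_i$ vanish on the family, so its class is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
Choose distinct primes $p_1,\dots,p_{n-1}$ with product $N$, and let $g$ be any multiple of $N$ larger than $\sum N/p_i$. Let $\alpha:\Mbar_{0,n}\to\Mbar_g$ attach a fixed curve of genus $N/p_i$ at the $i$th point for $i<n$, and the remaining genus at the $n$th point.

For an even function $f:\ZZ/N\to\QQ$ with $f(0)=0$, let $D(f)=-\sum f(i)\delta_i$. Its degree on a rational family $x$ is that of
\[
\sum_vf(w_v)\psi_v-\sum_If\Big(\sum_{v\in I}w_v\Big)\Delta_I .
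\]
This class is pulled back under forgetting any points of weight zero in $\ZZ/N$, and similarly modulo any period of $f$. Let $V_i$ be the set of points $v$ with $p_i\nmid w_v$, and let $V=\bigcup V_i$. No $V_i$ is a singleton.

Let $f_{ij}$ be the indicator function of $w\not\equiv0\pmod{p_ip_j}$, and put $E=\sum_{i<j}D(f_{ij})$. The degree $D(f_{ij})\cdot x$ is zero if $|V_i\cup V_j|\le3$. Otherwise it is at least the degree of the ample log canonical class $\sum\psi_v-\sum\Delta_I$ of $\Mbar_{0,V_i\cup V_j}$. Hence $E\cdot x\ge0$ and $\alpha^*E=0$. Moreover, all cross-ratios within $V_i\cup V_j$ are \defn{small}, meaning that their degrees are at most a fixed multiple of $E\cdot x$.

Fix a basis of boundary divisors $\Delta_I$ on $\Mbar_{0,n}$, with $n\notin I$. For $D=\sum c_I\Delta_I$ in this basis, define $f_D(w)=-c_{\{i:\,p_i\nmid w\}}$, where unlisted coefficients are zero. Call $x$ a \defn{star} if the nonempty $V_i$ are pairs with a common point $v_0$. In that case, define a configuration $x'$ on $\{1,\dots,n\}$ by sending $i$ to the other point of $V_i$ if $V_i\ne\emptyset$, and all remaining labels to $v_0$. Comparing coefficients gives
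\begin{equation}\label{eq:star}
D(f_D)\cdot x=D\cdot x'.
\end{equation}
In particular $\alpha^*D(f_D)=D$.

We claim that if $x$ is not a star, then all cross-ratios in $V$ are small.

\textbf{Case 1.} If some $V_i$ has at least three points, place three of them at $\infty,0,1$. Then every other point of $V$ is a small function.

\textbf{Case 2.} Otherwise the nonempty $V_i$ are pairs. Either $|V|\le3$, or two of them are disjoint, say $V_1=\{\infty,0\}$ and $V_2=\{1,a\}$ with $a$ small. If another pair meets $V_1\cup V_2$, then both of its points are small, as in Case 1. If a pair $\{y,\nu y\}$ is disjoint from $V_1\cup V_2$, then $\nu$ and
\[
\nu'=\frac{(y-1)(\nu y-a)}{(y-a)(\nu y-1)}
\]
are small. This is a quadratic equation for $y$ with small coefficients and leading coefficient $\nu(1-\nu')\ne0$. So $y$ is small, and the claim holds.

Consequently, for each $D$ there is an $M$ such that $|D(f_D)\cdot x|\le M\,E\cdot x$ whenever $x$ is not a star. If $D$ is nef, then by \eqref{eq:star} the divisor $D(f_D)+ME$ is nonnegative on all rational families. By Theorem \ref{thm:GKM}, $D$ is the pullback under $\alpha$ of a nef divisor.

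Finally, suppose $\alpha_*\gamma\in\NE(\Mbar_g)$. By Lemma \ref{lem:flag}, it is a positive combination of rational families $x$, and each has $E\cdot x=0$. Those that are not stars have degree zero on every $D(f_D)$. By \eqref{eq:star}, $\gamma$ is the corresponding combination of the classes $[x']$ of the stars, so $\gamma\in\NE(\Mbar_{0,n})$. Thus $\iota=\alpha_*$ satisfies Definition \ref{def:slice}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} V.~Alexeev, \emph{The F-conjecture is false}, arXiv:2612.44920.
\bibitem{Ap} V.~Alexeev, \emph{Counterexamples to the F-conjecture in positive characteristic}, arXiv:2612.44928.
\bibitem{CT} A.-M.~Castravet and J.~Tevelev, \emph{Rigid curves on $\Mbar_{0,n}$ and arithmetic breaks}, arXiv:1109.6705.
\bibitem{FM} M.~Fedorchuk and A.~Mellit, \emph{Symmetric and non-symmetric F-conjectures are equivalent}, arXiv:2507.12434.
\bibitem{GHP} L.~Gerritzen, F.~Herrlich and M.~van der Put, \emph{Stable $n$-pointed trees of projective lines}, Indag. Math. \textbf{50} (1988).
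\bibitem{GKM} A.~Gibney, S.~Keel and I.~Morrison, \emph{Towards the ample cone of $\Mbar_{g,n}$}, J. Amer. Math. Soc. \textbf{15} (2002).
\bibitem{GGL} M.~Gillespie, S.~T.~Griffin and J.~Levinson, \emph{A proof of a conjecture by Monin and Rana on equations defining $\Mbar_{0,n}$}, arXiv:2209.06688.
\bibitem{HS} A.~W.~Hales and E.~G.~Straus, \emph{Projective colorings}, Pacific J. Math. \textbf{99} (1982).
\bibitem{H} R.~Hartshorne, \emph{Ample Subvarieties of Algebraic Varieties}, Lecture Notes in Math. 156, Springer, 1970.
\bibitem{Ke} S.~Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. \textbf{330} (1992).
\bibitem{KM} S.~Keel and J.~McKernan, \emph{Contractible extremal rays on $\Mbar_{0,n}$}, arXiv:alg-geom/9607009.
\bibitem{KT} S.~Keel and J.~Tevelev, \emph{Equations for $\Mbar_{0,n}$}, Internat. J. Math. \textbf{20} (2009).
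\bibitem{Ma} Yu.~Matiyasevich, \emph{Hilbert's Tenth Problem}, MIT Press, 1993.
\bibitem{MR} L.~Monin and J.~Rana, \emph{Equations of $\Mbar_{0,n}$}, in Combinatorial Algebraic Geometry, Fields Inst. Commun. 80, Springer, 2017.
\bibitem{P} B.~Poonen, \emph{Automorphisms mapping a point into a subvariety}, arXiv:0902.3571.
\bibitem{R} R.~T.~Rockafellar, \emph{Convex Analysis}, Princeton University Press, 1970.
\bibitem{Y} T.~Yasuda, \emph{The isomorphism problem of projective schemes and related algorithmic problems}, arXiv:2107.09277.
\end{thebibliography}

\end{document}
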